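\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}

\title{The Hilbert Property for Kummer surfaces over the ground field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract}. Let $A$ be an abelian surface over a number field $k$ with $\End(A_{\bar k})=\Z$. We prove that the $k$-rational points of its Kummer surface form a non-thin set. The degree of the polarization is arbitrary, the field is not enlarged, and nothing is assumed on $A(k)$. This answers a question of Corvaja and Zannier for all Kummer surfaces of Picard number $17$. In higher Picard number we answer it when the Galois module $A[2]$ is irreducible. We also show that every abelian surface with Zariski dense rational points has infinitely many quadratic twists with the same property.

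\section{Introduction}

We begin with some terminology, for which we refer to \cite{Se} and to the survey \cite{FJ}. Throughout, $k$ is a number field and $G=\Gal(\bar k/k)$.

\begin{definition}
Let $X$ be an integral variety over $k$. A subset of $X(k)$ is \emph{thin} if, outside a proper closed subset, it is covered by finitely many sets $\pi_i(Y_i(k))$, where $Y_i$ is integral and $\pi_i\colon Y_i\to X$ is dominant, generically finite and of degree $\ge2$. The variety $X$ has the \emph{Hilbert property} (HP) if $X(k)$ is not thin.
\end{definition}

Hilbert's irreducibility theorem says that $\PP^1$ has the HP. Corvaja and Zannier \cite{CZ} showed that a smooth projective variety with the HP is algebraically simply connected, and they conjectured the converse for varieties with Zariski dense rational points. They singled out the case of the Kummer surface $\Km(A)$ of an abelian surface $A$, that is, the K3 surface obtained by resolving the sixteen nodes of $A/\pm1$.

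\begin{prob}[\cite{CZ}, Appendix 1]\label{problem}
Let $A$ be an abelian surface over $k$ such that the $k$-rational points of $\Km(A)$ are Zariski dense. Does $\Km(A)$ have the HP over $k$?
\end{prob}

Gvirtz-Chen and Mezzedimi \cite{GM} proved that the HP holds after a finite extension of $k$. Over $k$ itself, the following cases are known.

\begin{thm}[Demeio \cite{De}, Proposition 4.2.1]\label{demeio}
If $A$ is the product of two elliptic curves of positive rank over $k$, then $\Km(A)$ has the HP.
\end{thm}

\begin{thm}[Gvirtz-Chen and Huang \cite{GH}]
If $A$ is the Jacobian of a curve of genus $2$ over $k$, then $\Km(A)$ has the HP.
\end{thm}

As noted in \cite{GH}, Demeio's proof only needs the density of the rational points of $\Km(A)$. Both theorems concern principally polarized surfaces. The general case does not reduce to them: $A$ need not be isogenous over $k$ to such a surface, and an isogeny which is not an isomorphism sends all rational points of one Kummer surface into a thin subset of the other. Our first result covers every degree of polarization.

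\begin{thm}\label{main}
Let $A$ be an abelian surface over $k$ with $\End(A_{\bar k})=\Z$; equivalently, assume that $\Km(A)$ has geometric Picard number $17$. Then $\Km(A)$ has the HP over $k$.
\end{thm}

Here Zariski density is part of the conclusion. Our second result puts no restriction on the endomorphisms.

\begin{thm}\label{irreducible}
Let $A$ be an abelian surface over $k$ such that $A[2]$ is an irreducible $G$-module. If the rational points of $\Km(A)$ are Zariski dense, then $\Km(A)$ has the HP over $k$.
\end{thm}

We do not settle Problem \ref{problem} for surfaces which have both extra endomorphisms and reducible $2$-torsion. For these we obtain only the following weaker statement, which holds for all $A$ and is proved in the last section.

\begin{thm}\label{twists}
Let $A$ be an abelian surface over $k$ with $A(k)$ Zariski dense. Then the quadratic twist $A^c$ has Zariski dense rational points for infinitely many $c\in k^*/k^{*2}$.
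\end{thm}

In \cite{CZ} rational points are moved alternately along two elliptic fibrations. Demeio \cite{De}, and Coccia \cite{Co} for integral points, handle the curves contracted by both fibrations through the simple connectedness of their complement. We use this scheme, but $\Km(A)$ may have no elliptic fibration over $k$. We therefore move points along the twists of abelian surfaces, by the theorem of \cite{CDJLZ}, which was first applied to Kummer surfaces in \cite{GH}.

The main task is then to present $\Km(A)$ as a Kummer surface in a second, Galois-stable way, sharing few exceptional curves with the first. We start from the $(-2)$-curve attached to a Pell equation by Bauer and Szemberg \cite{BS}; see \cite{Fu} for its pullback under isogenies. Roulleau and Sarti \cite{RS} used this curve to exchange a few of the sixteen curves, whereas we have to exchange most of them. In one degree we use a rational curve instead, in the spirit of \cite{GH}.

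\section{Some results on Kummer surfaces}

Curves and N\'eron--Severi groups are taken over $\bar k$, unless otherwise stated. Let $X$ be a K3 surface over $k$ with $X(k)\neq\emptyset$. Then every class in $\NS(X)^G$ comes from a divisor defined over $k$.

A \emph{root} is a class of square $-2$. We use the following facts (see \cite{Hu}, Chapters 2 and 8). If $r$ is a root, then $r$ or $-r$ is effective. A class in the closed positive cone is nef if and only if it is non-negative on all effective roots. A non-zero nef class of square $0$ is a multiple of the fiber of a genus one fibration. The Weyl orbit of a non-zero isotropic class in the closed positive cone contains exactly one nef class. In particular, if $\NS(X)^G$ is isotropic, then $X$ has a genus one fibration $X\to\PP^1$ defined over $k$.

A set of sixteen disjoint smooth rational curves on $X$ will be called a \emph{configuration}.

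\begin{thm}[Nikulin \cite{Ni}]\label{nikulin}
A complex K3 surface contains at most sixteen disjoint smooth rational curves. The sum of the curves of a configuration is divisible by $2$. The associated double cover is the blow-up of a complex torus at its $2$-torsion points, with covering involution induced by $-1$.
\end{thm}

Let $\cE=\{E_y: y\in A[2]\}$ be the standard configuration of $\Km(A)$. Note that $E_0\cong\PP^1_k$. For $D\in\NS(A)$ let $\bar D\in\NS(\Km(A))_\Q$ be the class having the same pullback as $D$ to the blow-up of $A$ at $A[2]$. Let $\langle\ ,\ \rangle_D$ be the Weil pairing of $D$ on $A[2]$, with values in $\Z/2$; it vanishes exactly when $D\in2\NS(A)$. For $m\colon A[2]\to\Z$ we put
\[
[D;m]=\bar D-\tfrac12\sum m_yE_y .
\]
Then $[D;m]\cdot E_y=m_y$ and $[D;m]\cdot[D';m']=\frac12\left(D\cdot D'-\sum m_ym'_y\right)$.

\begin{lem}\label{NS}
The group $\NS(\Km(A))$ consists of the classes $[D;m]$ such that
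\[
m_{y+y'}+m_y+m_{y'}+m_0\equiv\langle y,y'\rangle_D \pmod 2\qquad\text{for all } y,y'.
\]
\end{lem}
\begin{proof}
Line bundles on $\Km(A)$ correspond to $\pm1$-linearized line bundles on the blow-up of $A$, with trivial action on the fibers over the fixed curves. The signs by which $-1$ acts on the fibers of a symmetric bundle of class $D$ over $A[2]$ form a quadratic function with polar form $\langle\ ,\ \rangle_D$ (\cite{BL}, \S4.7). The sixteen symmetric bundles, each with its two linearizations, give all $32$ such functions.
\end{proof}

Consider a $G$-stable configuration on $X$ and a point $x\in X(k)$ outside it. The double cover of Theorem \ref{nikulin} has a $k$-form with a rational point above $x$. Blowing down, and taking this point as origin, we get an abelian surface $A_x$ over $k$. As $x$ varies, these surfaces are quadratic twists of one another. We call the configuration \emph{simple} if they are simple over $k$. This is automatic when $X$ has Picard number $17$. It is also automatic when $\NS(X)^G$ is anisotropic, since an elliptic curve in $A_x$ defined over $k$ gives an invariant isotropic class.

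\begin{definition}
A \emph{structure} $\cS$ on $X$ is either a simple $G$-stable configuration or a genus one fibration defined over $k$. The \emph{curves of $\cS$} are the sixteen curves in the first case, and the components of the fibers in the second.
\end{definition}

We need Merel's theorem \cite{Me}, by which the order of a torsion point of an elliptic curve over $k$ is bounded in terms of $k$. We also need the following result.

\begin{thm}[\cite{CDJLZ}, Theorem 1.3]\label{cdjlz}
Let $T$ be an abelian variety over $k$ and $\Omega\subseteq T(k)$ a Zariski dense subgroup. Let $Y_i\to T$ be finitely many finite surjective ramified morphisms, with $Y_i$ normal and integral. Then some coset of a finite index subgroup of $\Omega$ contains no image of a point of any $Y_i(k)$.
\end{thm}

Let $Z\to X$ be the normalization of $X$ in a finite Galois extension of $k(X)$, with group $\Gamma$. If $Z$ is \'etale over $x\in X(k)$, let $D(x)\subseteq\Gamma$ be the decomposition group, defined up to conjugacy. For a normal subgroup $N$, let $D_N(x)\subseteq\Gamma/N$ be the decomposition group in $Z/N$. A point with $D(x)=\Gamma$ lifts to no $Z/H$ with $H\neq\Gamma$. To prove the HP it therefore suffices to show that, for every $Z$, such points are Zariski dense.

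For a structure $\cS$, let $N_\cS$ be the normal subgroup of $\Gamma$ generated by the inertia groups of the prime divisors of $Z$ which do not lie over curves of $\cS$.

\begin{prop}\label{move}
Put $N=N_\cS$. There is a proper closed subset $X_0\subset X$ with the following property. For $x\in X(k)\setminus X_0$, the cover $Z/N$ is \'etale over $x$, and the points $x'\in X(k)$ for which $D(x')$ is the full preimage of $D_N(x)$ are Zariski dense
\begin{enumerate}
\item in $X$, if $\cS$ is a configuration;
\item in the fiber through $x$, if $\cS$ is a fibration.
\end{enumerate}
In the first case $X_0$ consists of the sixteen curves and finitely many points.
\end{prop}
\begin{proof}
Let $T$ be $A_x$ in the first case, and the fiber through $x$, with origin $x$, in the second. We first check that $T(k)$ is Zariski dense in $T$ for $x$ outside a suitable $X_0$.

In the first case, fix a point $x_0$ and write the covering involution of $A_{x_0}$ as $P\mapsto Q-P$. The point $x$ lifts to a point $P\in A_{x_0}$ of degree $\le2$, and the difference of its two lifts to $A_x$ corresponds to $Q-2P$. There are only finitely many torsion points of degree $\le 2$. So $T(k)$ is infinite for all but finitely many $x$, and it is then dense because $T$ is simple.

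In the second case, let $H_0$ be an ample divisor over $k$, of degree $r$ on the fibers. The map $x\mapsto rx-H_0|_T$ is finite from each smooth fiber to its Jacobian. By Merel's theorem its value has infinite order for $x\in X(k)$ outside a proper closed subset.

By purity of the branch locus, $Z/N$ is \'etale outside the sixteen curves, or outside finitely many fibers, and it induces an \'etale $\Gamma/N$-torsor on $T$. For a suitable $n\ge1$ the pullback of this torsor under multiplication by $n$ is geometrically trivial, so it comes from $k$. Its fibers over the points of $\Omega=nT(k)$ are therefore all isomorphic to its fiber over the origin.

Next, each prime divisor of $Z$ used in the definition of $N$ meets every irreducible component of the pullback of $Z$ to $T$. In the first case this holds because $T$, with sixteen points removed, is finite \'etale over the complement of the configuration. In the second case it holds for almost all fibers, because a horizontal divisor surjects onto the curve in the Stein factorization of $Z\to\PP^1$. Thus the inertia groups on each component generate $N$. Consequently, if a subgroup $H\subset\Gamma$ does not contain $N$, then every component of the normalized pullback of $Z/H$ is ramified over $T$.

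We apply Theorem \ref{cdjlz} to all these components. It gives a Zariski dense subset of $\Omega$ whose images $x'$ satisfy $D(x')\supseteq N$ and $D_N(x')=D_N(x)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on $X=\Km(A)$. We first produce a Zariski dense set of rational points. The curves found along the way will also provide the second structure.

\subsection{The nef cone and the density of rational points}

For the moment $A$ is arbitrary. Let $V\subseteq A[2]$ be a $G$-stable subgroup, and put
\[
B=A/V,\qquad W=A[2]/V\subseteq B[2],\qquad J=B[2]\setminus W .
\]
Let $F_y$, for $y\in B[2]$, be the exceptional curves of $Y=\Km(B)$, and let $Y_J$ be obtained by contracting those with $y\in J$. The group $V$ acts on $X$ by translations, and the quotient map is a finite morphism $\varphi\colon X\to Y_J$. It is \'etale outside the nodes, the points above the nodes have stabilizers of order $2$, and it maps $E_y$ isomorphically onto $F_{y+V}$. We work in one of two situations:
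\begin{enumerate}
\item[(a)] $V=A[2]$, so that $B=A$, $W=0$, and $\varphi$ is induced by multiplication by $2$;
\item[(b)] $\NS(B)=\Z M$, $W$ has order $4$, and $\langle\ ,\ \rangle_M$ is non-degenerate on $W$.
\end{enumerate}

Consider the orthogonal sum
\[
\Lambda=\NS(B)\oplus\bigoplus_{w\in W}\Z e_w,\qquad e_w^2=-1 .
\]
We extend $D\mapsto\bar D$ to $\Lambda$ by $\bar e_w=F_w/2$, so that $\bar\lambda^2=\lambda^2/2$. This identifies $\Lambda_\Q$ with $\NS(Y_J)_\Q$. Let $\cN\subset\Lambda_{\mathbb R}$ be the cone of those $\lambda$ for which $\bar\lambda$ is nef; it has non-empty interior. If $\mu\in\Lambda$ has square $-1$, then $2\bar\mu$ is a root. We call $\mu$ \emph{exceptional} if this root is effective.

\begin{lem}\label{walls}
The cone $\cN$ is cut out of the closed positive cone by the inequalities $\lambda\cdot\mu\ge0$, with $\mu$ exceptional.

Let $v\in\cN$ with $v^2>0$. The exceptional vectors $\mu_1,\dots,\mu_s$ orthogonal to $v$ are pairwise orthogonal. They correspond to disjoint smooth rational curves $R_1,\dots,R_s$ on $Y$, each of one of two kinds:
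\begin{enumerate}
\item $R_i$ has class $2\bar\mu_i$;
\item $R_i$ has class $\bar\mu_i-\frac12\sum_{y\in T_i}F_y$, where $T_i\subset J$ has three elements.
\end{enumerate}
The triples $T_i$ are disjoint, and in situation {\rm(a)} each $T_i\cup\{0\}$ is a subgroup. If the component of $\mu_i$ in $\NS(B)$ is divisible by $2$, then $R_i$ is of the first kind.
\end{lem}
\begin{proof}
Write a root of $Y$ as $[D;m]=\bar\lambda-\frac12\sum_Jm_yF_y$. Then $\lambda^2=-4+\sum_Jm_y^2$. An effective root with $\lambda^2\ge0$ has $\lambda$ in the closed positive cone, and imposes no condition. If $\lambda^2<0$, then $m$ is odd at no more than three points of $J$.

In situation (a), recall that a non-zero function of degree $\le2$ on $\mathbb F_2^4$ is non-zero at four points at least, and at exactly four only if they form an affine plane. In situation (b), if $D\in2\NS(B)$, then $m \bmod 2$ is affine with at most seven non-zero values, so it vanishes. If $D\notin2\NS(B)$, then $m$ takes an odd value on every coset of $W$. In both situations, Lemma \ref{NS} leaves two possibilities:
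\begin{itemize}
\item $D$ and $m$ are even, $m$ vanishes on $J$, and $\lambda=2\mu$ with $\mu^2=-1$;
\item $D\notin2\NS(B)$, $m$ equals $\pm1$ on a triple in $J$ and vanishes on the rest of $J$, and $\lambda^2=-1$.
\end{itemize}
This proves the first assertion. The triple is determined by $\lambda$, since two choices would give a non-zero affine function with at most six non-zero values.

The $\mu_i$ are orthogonal because $v^\perp$ is negative definite. By the above, the roots orthogonal to $\bar v$ are the $\pm F_y$ with $y\in J$, the $\pm2\bar\mu_i$ and, for certain $i$, the classes $\pm\bar\mu_i+\frac12\sum_{T_i}\pm F_y$. The irreducible curves orthogonal to $\bar v$ are the effective roots in this list which are not sums of two effective ones. These are the $F_y$ and the classes $R_i$ of the statement. For $i\neq j$, the number $R_i\cdot R_j\ge0$ equals $-\frac12|T_i\cap T_j|$ if both curves are of the second kind, and $0$ otherwise. So it is always $0$.
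\end{proof}

A curve of the first kind avoids the nodes of $Y_J$, so its preimage in $X$ consists of $|V|$ disjoint smooth rational curves. A curve of the second kind meets three of the $F_y$, $y\in J$, transversally, so its preimage is smooth. Each component of this preimage is a $(\Z/2)^2$-cover of $\PP^1$ branched at three points. In situation (a) the preimage therefore consists of four disjoint smooth rational curves.

\begin{lem}\label{ray}
In situation {\rm(a)}, let $L$ be a $G$-invariant ample class on $A$. Let $v=L-te_0$, with $t$ maximal such that $v\in\cN$. Then $t>0$, and one of the following holds.
\begin{enumerate}
\item $v^2=0$. Then $L^2$ is a square, and $\varphi^*\bar v$ defines a genus one fibration of $X$ over $k$ for which every $E_y$ is horizontal.
\item $v^2>0$. Then Lemma \ref{walls} gives $s\ge1$ curves $R_i$, permuted by $G$ and different from $E_0$.
\end{enumerate}
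\end{lem}
\begin{proof}
Since $\NS(A)$ is even, $e_0$ is the only exceptional vector orthogonal to $L$. The hyperplanes $\mu^\perp$ are locally finite in the positive cone, which gives $t>0$ and (2). If $L^2$ is not a square, a positive solution of $\ell^2-L^2a^2=1$ gives an exceptional vector $aL-\ell e_0$. Then $t\le aL^2/\ell$, and so $v^2>0$. Hence in case (1) the class $v$ is rational and invariant, and $\varphi^*\bar v\cdot E_y=t>0$.
\end{proof}

For the rest of this section we assume $\NS(A)=\Z L$, with $L$ ample and $L^2=2d$, except in \S\ref{topology}. In situation (a) the lattice $\Lambda$ now has rank $2$. If $2d$ is a square, its only vectors of square $-1$ are $\pm e_0$, and case (1) of Lemma \ref{ray} occurs. Otherwise case (2) occurs, with a single curve $R_1$ and $\mu_1=aL-\ell e_0$, where $\ell^2-2da^2=1$.

\begin{prop}\label{density}
The set $X(k)$ is Zariski dense.
\end{prop}
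\begin{proof}
Suppose that $2d$ is not a square. The curve $R_1$ is defined over $k$. If it is of the second kind, then $R_1\cdot E_0=\ell$ is odd. If it is of the first kind, it forms a configuration with the $E_y$, $y\neq0$, and half the sum of this configuration is an invariant class of degree $-1$ on $R_1$. In both cases $R_1\cong\PP^1_k$. Almost all its rational points lift to points of infinite order on quadratic twists of $A$. These twists are simple, so the result follows.

Suppose that $2d$ is a square, and let $f$ be the class of a fiber of the fibration of Lemma \ref{ray}. The group $A[2]$ preserves $f$ and the $2$-form of $X$. The kernel $K$ of its action on the base acts on the general fiber by translations, so $|K|\le4$. The quotient embeds in $\mathrm{PGL}_2$. Hence $K$ and $A[2]/K$ are both Klein four-groups.

We claim that $K$ is transitive on the components of any fiber $\Phi$. The $A[2]$-invariant part of $\NS(X)_\Q$ has rank $2$, so the stabilizer of $\Phi$ is transitive on them. If the claim fails, this stabilizer is $\langle K,\tau\rangle$, where $\tau$ preserves no component of $\Phi$. Now $\tau$ has fixed points on $X$. They lie in the two fibers preserved by $\tau$, and $A[2]$ exchanges these fibers, so there is a fixed point $p\in\Phi$. Since $\tau$ acts as $-1$ on the tangent space at $p$, a component through $p$ is tangent there to its image. So $\Phi$ has type III and $K$ fixes $p$. This is impossible, because $\mathrm{SL}_2$ contains no Klein four-group.

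By the claim, a $K$-invariant rational combination of components of fibers is a multiple of $f$. The divisor $\Delta=\sum E_y-16E_0$ is defined over $k$ and has degree $0$ on the fibers. Its average over $K$ is $\sum E_y-4\sum_{y\in K}E_y$, which has negative square. So $\Delta$ has infinite order on the generic fiber. By Merel's theorem it has infinite order on almost all fibers over $k$. Therefore almost all fibers through points of $E_0(k)$ have infinitely many rational points.
\end{proof}

\subsection{Topology of complements of exceptional curves}\label{topology}

Here $A$ is again arbitrary. For $I\subseteq A[2]$ put $U_I=X\setminus\bigcup_{y\in I}E_y$.

\begin{lem}\label{pi1}
If $I\neq A[2]$, then $\pi_1(U_I(\mathbb C))$ is the quotient of $A[2]$ by the differences of points outside $I$. If $I$ is the complement of a subgroup $V$, the connected double covers of $U_I$ come from the maps $\Km(B')\dashrightarrow X$ induced by the isogenies $\psi\colon B'\to A$ of degree $2$ with $\psi(B'[2])\supseteq V$.
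\end{lem}
\begin{proof}
Write $A(\mathbb C)=\mathbb C^2/\Pi$ and $A[2]=\Pi/2\Pi$. The complement of all sixteen curves has fundamental group $\Pi\rtimes\{\pm1\}$. The loops around $E_y$ are the maps $z\mapsto\omega-z$ with $\omega\equiv y$. Putting back $E_y$ kills these elements. For one value of $y$ the quotient is $\Pi/2\Pi$, and each further $y'$ kills $y-y'$. When $I=A[2]\setminus V$, the subgroups of index $2$ are thus the images of the groups $\Pi'\rtimes\{\pm1\}$, where $\Pi'/2\Pi$ is a hyperplane containing $V$. We take $B'=\mathbb C^2/\Pi'$.
\end{proof}

\begin{prop}\label{criterion}
Assume that $A$ is simple over $k$ and that $X(k)$ is Zariski dense. Let $\cS$ be a structure, and let $I$ be the set of $y$ such that $E_y$ is a curve of $\cS$. Then $X$ has the HP in each of the following cases:
\begin{enumerate}
\item the complement of $I$ lies in no proper affine subspace of $A[2]$;
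\item $I\neq A[2]$, and $X$ contains a curve $R\cong\PP^1_k$, not in $\cE$, over which no connected \'etale double cover of $(U_I)_{\bar k}$ splits.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Z$ and $\Gamma$ be as in Proposition \ref{move}. Let $\Gamma_0\subseteq\Gamma$ be the subgroup acting trivially on the constants, and put $N=N_\cE N_\cS$. The cover $Z/N$ is \'etale over $U_I$, so $\Gamma_0/N$ is a quotient of the group of Lemma \ref{pi1}.

In case (1) we have $N=\Gamma_0$, and $D_N(x)=\Gamma/N$ for every $x$. In case (2), every proper subgroup of $\Gamma_0/N$ lies in one of index $2$, so $Z/N$ remains connected over $R\cap U_I$. Hilbert's theorem then gives $D_N(x)=\Gamma/N$ for infinitely many $x\in R(k)$.

In both cases we may apply Proposition \ref{move} to $\cE$ and to one such $x$. We get a Zariski dense set of points $x'$ with $D(x')\supseteq N_\cE$ and $D(x')N=\Gamma$, hence with $D(x')N_\cS=\Gamma$. Applying Proposition \ref{move} to $\cS$ and to these points, we get a Zariski dense set of points $x''$ with $D(x'')=\Gamma$.
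\end{proof}

\subsection{The HP for $d\neq4$}

If $2d$ is a square, we use the fibration of Lemma \ref{ray}. If $R_1$ is of the first kind, its preimage under $\varphi$ is a $G$-stable configuration containing no $E_y$. In both cases Proposition \ref{criterion} applies with $I=\emptyset$.

We may therefore assume that $R_1$ is of the second kind. Then $a$ is odd, and $2da^2=\ell^2-1\equiv0\pmod 8$ gives $d=4\delta$, where $2\delta$ is not a square. Let $V$ be the radical of $\langle\ ,\ \rangle_L$. In a symplectic basis of type $(1,4\delta)$, passing to $B=A/V$ halves the second pair of basis vectors. So $L$ descends to a class $M$ of type $(1,\delta)$, and we are in situation (b). We write
\[
\Lambda=\Z M\oplus\Z e_0\oplus\Z e_1\oplus\Z e_2\oplus\Z e_3,\qquad M^2=2\delta,\qquad\sigma=e_1+e_2+e_3 .
\]
The group $G$ acts through the group $S_3$ permuting $e_1,e_2,e_3$. The letters $a$ and $\ell$ are now free again.

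By Lemma \ref{walls}, $\cN$ is the closure of a chamber for the hyperplanes orthogonal to the vectors of square $-1$. It is the chamber containing $M-\epsilon(e_0+\sigma)$ for small $\epsilon>0$, so $S_3$ preserves it. Let $\mathfrak A$ be the group of isometries of $\Lambda$ which preserve $\cN$ and commute with $S_3$.

Suppose that a point of $\cN$ of positive square is orthogonal to four exceptional vectors $r_0,\dots,r_3$, on which $S_3$ acts as on $e_0,\dots,e_3$. Their orthogonal complement is generated by some $M'\in\cN$ of square $2\delta$, and $M'-\epsilon\sum r_i$ is interior to $\cN$. Hence
\begin{equation}\label{frame}
M\mapsto M',\qquad e_i\mapsto r_i
\end{equation}
defines an element of $\mathfrak A$.

\begin{lem}\label{even}
Let $\gamma\in\mathfrak A$ be congruent to the identity modulo $2$. Then $X$ has a $G$-stable configuration which contains $E_y$ if and only if $e_{y+V}$ is one of $\gamma e_0,\dots,\gamma e_3$. If $\gamma\sigma\neq\sigma$, then $X$ has the HP.
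\end{lem}
\begin{proof}
The vectors $\gamma e_i$ are exceptional and orthogonal to $\gamma M$, and their $M$-coefficients are even. They give four disjoint curves of the first kind, whose preimages form the required configuration. If $\gamma\sigma\neq\sigma$, the orbit $\{e_1,e_2,e_3\}$ contains no $\gamma e_i$. Then $I\subseteq V$, and Proposition \ref{criterion}(1) applies.
\end{proof}

We construct two elements $\alpha,\beta\in\mathfrak A$ by following edges of $\cN$ from $M$.

First follow $M-te_0$. Since $2\delta$ is not a square, we leave $\cN$ at a point of positive square, as in Lemma \ref{ray}. The new exceptional vector at that point is orthogonal to $e_1,e_2,e_3$. So it is $\kappa M-\ell e_0$, with $\kappa,\ell>0$ and $\ell^2-2\delta\kappa^2=1$. The isometry \eqref{frame} is
\[
\alpha(M)=\ell M-2\delta\kappa e_0,\qquad \alpha(e_0)=\kappa M-\ell e_0,\qquad\alpha(e_i)=e_i\quad(i=1,2,3).
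\]
This is the reflection in $n=\kappa M-(\ell+1)e_0$.

Next follow $M-t\sigma$, and let $v=M-t_0\sigma$ be the last point in $\cN$. Consider positive solutions of
\begin{equation}\label{pell}
b^2-6\delta a^2\in\{1,3\}.
\end{equation}
If the value is $1$, write $b=3z-\varepsilon$ with $\varepsilon=\pm1$; then $aM-z\sigma+\varepsilon e_i$ is exceptional for $i=1,2,3$. If the value is $3$, write $b=3z$; then $aM-z\sigma$ is exceptional. These vectors have product $2\delta a-tb$ with $M-t\sigma$. Hence
\begin{equation}\label{minimal}
t_0\le2\delta a/b\qquad\text{for every positive solution of \eqref{pell}.}
\end{equation}

If $v^2=0$, this shows that $6\delta$ is a square. Then $v$ is rational, $\varphi^*\bar v$ defines a fibration with $I\subseteq V$, and Proposition \ref{criterion}(1) applies.

So let $v^2>0$. The exceptional vectors other than $e_0$ which are orthogonal to $v$ are linearly independent and permuted by $S_3$. They lie in $\langle v,e_0\rangle^\perp$, which is the sum of the trivial and the standard representation. There are thus two cases.

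\smallskip
\noindent\emph{Case 1: they form an orbit $r_1,r_2,r_3$.} Invariance under transpositions and $(r_i-r_j)^2=-2$ give $r_i=aM-z\sigma+\varepsilon e_i$ with $\varepsilon=\pm1$. Here $a>0$, and $b=3z-\varepsilon$ satisfies $b^2-6\delta a^2=1$. So $b$ is odd and $z$ is even. The isometry \eqref{frame} is
\[
\beta(M)=bM-2\delta a\sigma,\qquad\beta(e_0)=e_0,\qquad\beta(e_i)=r_i .
\]

\noindent\emph{Case 2: there is a single vector $r_0=aM-z\sigma$.} Then $3z^2-2\delta a^2=1$, so $\delta$ is odd, and $t_0=2\delta a/(3z)$. The vector $u=3zM-2\delta a\sigma$ is proportional to $v$ and has square $6\delta$. Comparing discriminants, we see that the $S_3$-invariant vectors orthogonal to $r_0$ form the lattice $\Z u\oplus\Z e_0$. We continue along $u-te_0$. The vectors
\[
r_i=azM-ze_0-z^2\sigma+e_i\qquad(i=1,2,3)
\]
are exceptional, have sum $au-3ze_0$, and are orthogonal to $u-te_0$ for $t=3t_0$.

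Suppose that we left $\cN$ at some $t<3t_0$. The new exceptional vectors there would be orthogonal to $r_0$ and, as above, would form an orbit of one or three elements. Their sum would be $a'u-b'e_0$, for a positive solution $(a',b')$ of \eqref{pell} with $t=6\delta a'/b'$. This contradicts \eqref{minimal}. So $u-3t_0e_0\in\cN$, and \eqref{frame} gives $\beta\in\mathfrak A$ with $\beta(e_i)=r_i$ for $i=0,\dots,3$.

\smallskip
Now put $\gamma=\beta^{-1}\alpha\beta\alpha$. If $\kappa$ is even, then $\alpha$ is the identity modulo $2$. If $\kappa$ is odd, then $4\mid\delta$ and we are in Case 1. Modulo $2$, both $\alpha$ and $\beta$ then fix $M$ and add multiples of $M$ to the $e_i$, so they commute. Either way, $\gamma$ is the identity modulo $2$.

Since $\alpha\sigma=\sigma$, we have $\gamma\sigma=\sigma$ if and only if $n\cdot\beta\sigma=0$. In Case 1 we have $n\cdot\beta\sigma=6\delta\kappa a\neq0$. In Case 2 we have $n\cdot\beta\sigma=3z(2\delta\kappa a-\ell-1)$. If this vanishes, then squaring and using $2\delta\kappa^2=\ell^2-1$ gives
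\[
2\delta a^2=\frac{\ell+1}{\ell-1}\le2,
\]
because $\ell\ge3$. So $\delta=1$. By Lemma \ref{even}, the theorem is proved for $d\neq4$.

\subsection{The HP for $d=4$}

Now $\kappa$ is even. Lemma \ref{even}, applied to $\alpha$, gives a structure with $I=A[2]\setminus V$. We verify condition (2) of Proposition \ref{criterion} for
\[
R=3\bar L-\frac52E_0-\frac12\sum_{y\in V\setminus0}E_y-\sum_{y\in I}E_y .
\]
The characteristic function of $V$ has polar form $\langle\ ,\ \rangle_L$, so $R\in\NS(X)$. It is an effective root, since $R^2=\frac12(72-25-3-48)=-2$.

\begin{lem}
The class $R$ is that of a curve isomorphic to $\PP^1_k$.
\end{lem}
\begin{proof}
We first prove that
\begin{equation}\label{ineq}
R\cdot C>C^2/2\qquad\text{for every } C=[L;m]\in\NS(X)\text{ with }C^2\ge-2 .
\end{equation}
By Lemma \ref{NS}, the set where $m$ is odd is a coset of $V$, or the complement of a coset, or it meets every coset in two points. Put
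\[
q=\sum m_y^2\le12,\qquad h=5m_0+\sum_{V\setminus0}m_y+2\sum_Im_y .
\]
We must show that $h<20+q/2$. From $m_y\le m_y^2$ we get
\[
h\le2q+(5m_0-2m_0^2)-\sum_{V\setminus0}m_y^2\le2q+2\le20+q/2 .
\]
In the middle step we used that, if $m_0=1$, then $m$ is odd at another point of $V$. Equality throughout requires $q=12$ and $m_y\in\{0,1\}$ for $y\neq0$. It also requires that $m$ be odd either at two points of $V$ and ten of $I$, or at no point of $V$ and eight of $I$. Neither set is allowed, and \eqref{ineq} follows.

If $R$ is not irreducible, it has a component $C=[jL;m]\neq R$ with $R\cdot C<0$, $C^2=-2$ and $0\le j\le3$. We have $j\neq0$ because $R\cdot E_y>0$, and $j\neq1$ by \eqref{ineq}. If $j=2$, the class $C'=R-C$ satisfies $C'^2\ge-2$ and $R\cdot C'=C'^2/2$, against \eqref{ineq}. If $j=3$, then $R-C$ is a non-zero effective combination of the $E_y$, which forces $C^2<-2$.

So $R$ is a smooth rational curve. It is defined over $k$, and $R\cdot E_0=5$ is odd.
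\end{proof}

\begin{lem}
No connected \'etale double cover of $(U_I)_{\bar k}$ splits over $R$.
\end{lem}
\begin{proof}
Let $\psi\colon B'\to A$ be as in Lemma \ref{pi1}, with kernel $\{0,\tau\}$. The pairing of $L$ vanishes on the hyperplane $\psi(B'[2])\supset V$. Hence $\psi^*L=2L'$, where $L'$ has type $(1,2)$. The radical $V'$ of $\langle\ ,\ \rangle_{L'}$ has order $4$.

Suppose that the cover splits over $R$, and let $R'\subset\Km(B')$ be one of the two components. The curve $R$ has intersection number $2$ with each of the eight branch curves, so it must be tangent to each of them at a single point. Each lift of $R$ then meets each ramification curve once, transversally, and stays smooth when these curves are contracted. Thus $R'^2=-2$.

Translation by $\tau$ exchanges the two components, so $R'=[3L';m]$, with $m_y\ge0$ and $m_y+m_{y+\tau}=R\cdot E_{\psi(y)}$. These eight sums are $5,1,1,1,2,2,2,2$. We obtain
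\[
\sum m_y=16,\qquad\sum m_y^2=40 .
\]
Some $y_0$ has $m_{y_0}=5$, since otherwise $\sum m_y^2\le17+3+16$.

By Lemma \ref{NS}, the parity of $m_y+m_{y+\tau}$ is constant on $y_0+V'$. So $m_y\le1$ at the other three points of this coset, and the sum of $m$ over the coset is at most $8$.

Let $c$ be any other coset of $V'$. Let $m'$ be equal to $1$ on $c$, to $2$ at $y_0$, and to $0$ elsewhere. Then $[L';m']$ is an effective root. Its degree with respect to $\bar L'$ is smaller than that of $R'$, so $R'$ is not one of its components. Therefore
\[
0\le2R'\cdot[L';m']=12-10-\sum_{y\in c}m_y .
\]
Adding over the four cosets gives $\sum m_y\le8+3\cdot2=14$, a contradiction.
\end{proof}

Proposition \ref{criterion}(2) now completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{irreducible}}

When the Picard number is larger, Lemma \ref{ray} may give several curves $R_i$. The following proposition deals with this.

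\begin{prop}\label{cases}
Let $A$ be simple over $k$. Then at least one of the following holds.
\begin{enumerate}
\item There is a structure $\cS$ such that no $E_y$ is a curve of $\cS$.
\item There is a genus one fibration over $k$ for which some $E_y$ with $y\neq0$ is horizontal.
\item There are a $G$-stable subgroup $V\subset A[2]$ of order $4$ and a curve $R\cong\PP^1_k$ with $R\cdot E_y=1$ for $y\in V\setminus0$.
\end{enumerate}
\end{prop}
\begin{proof}
We work in situation (a). Suppose first that $\NS(X)^G$ is isotropic, and let $f$ be the class of a fiber of a fibration over $k$. If all the $E_y$ were vertical, we would have $f=\bar D$ with $D\in\NS(A)$ non-zero, invariant and isotropic. Then $A$ would contain an elliptic curve over $k$, which is excluded. So either (2) holds, or $E_0$ is the only horizontal one. In the latter case $f$ comes from $Y_J$, and $\varphi^*f$ defines a fibration as in (1).

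Suppose now that $\NS(X)^G$ is anisotropic. Then every $G$-stable configuration is simple, and we are in case (2) of Lemma \ref{ray}. The preimages of the $R_i$ form a $G$-stable set of disjoint smooth rational curves, none of which is in $\cE$. By Theorem \ref{nikulin}, either there is a single $R_i$ and it is of the first kind, or there are $s\le4$ of them and all are of the second kind. In the first case, and also for $s=4$, the preimages form a configuration, which gives (1).

In the remaining cases write $\mu_i=D_i-\ell_ie_0$. The $\ell_i$ are odd, since $D_i^2$ is even. If $s=1$, then $R_1\cdot E_0=\ell_1$, and (3) holds with $V=T_1\cup\{0\}$.

It remains to exclude $s=2$ and $s=3$. Put $T=\bigcup T_i$, $w=e_0+\sum\ell_i\mu_i$ and $\nu=w^2=\sum\ell_i^2-1>0$. The classes
\[
\bar w,\qquad\sum\bar\mu_i,\qquad\frac12\sum_{y\in T}E_y,\qquad\frac12\sum_{y\in J\setminus T}E_y
\]
are invariant and pairwise orthogonal. Up to a factor $\frac12$, they span the diagonal form
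\[
\langle\nu,-2,-6,-9\rangle,\quad\nu\equiv1\ (\mathrm{mod}\ 8),\qquad\text{or}\qquad\langle\nu,-3,-9,-6\rangle,\quad\nu\equiv2\ (\mathrm{mod}\ 8),
\]
for $s=2$ and $s=3$ respectively.

Both forms are indefinite, and their last three terms are isotropic over $\Q_p$ for $p\ge5$. Over $\Q_3$ the subforms $\langle-2,-9\rangle$ and $\langle-3,-6\rangle$ are isotropic. Over $\Q_2$, in the first case $\nu$ is a square. In the second case $\nu$ is a square times $18=3+9+6$ or $42=9\cdot4+6$. By the Hasse--Minkowski theorem both forms are isotropic over $\Q$, against our assumption.
\end{proof}

We can now prove Theorem \ref{irreducible}. Since $A[2]$ is irreducible, $A$ is simple over $k$ and case (3) does not occur. In case (1), Proposition \ref{criterion} applies with $I=\emptyset$. In case (2), the points $y$ with $E_y$ horizontal span a $G$-stable affine subspace containing a non-zero point. By irreducibility this subspace is all of $A[2]$, and Proposition \ref{criterion} applies again.

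\section{Quadratic twists with dense rational points}

We finally prove Theorem \ref{twists}. Given $c_1,\dots,c_r\in k^*$, we must find a further square class $c$ with $A^c(k)$ Zariski dense. Recall that every rational point of $X$ outside $\cE$ lifts to exactly one of the double covers $A^c\dashrightarrow X$.

Suppose that $A$ is simple over $k$. Only finitely many rational points of $X$ outside $\cE$ lift to torsion points. So it is enough to find infinitely many which lift to none of the $A^{c_j}$.

In cases (1) and (2) of Proposition \ref{cases}, some $E_y$ is not a curve of the structure $\cS$. Let $Z$ correspond to the compositum of the fields $k(A^{c_j})$. Each of them is ramified along $E_y$, so $N_\cS$ acts non-trivially on each of them. Proposition \ref{move} gives a Zariski dense set of points with $D(x')\supseteq N_\cS$, and these lift to no $A^{c_j}$. In case (3), the curve $R$ meets a branch curve transversally. Each double cover therefore stays geometrically irreducible over $R$, and we apply Hilbert's theorem.

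Suppose that $A$ is not simple over $k$. The statement is invariant under isogeny, so we may assume that $A$ is a product of two elliptic curves of positive rank. By Theorem \ref{demeio}, the rational points of $X$ lifting to no $A^{c_j}$ are Zariski dense. Those whose lift has a torsion coordinate lie on finitely many curves. Any other one gives a new class $c$ for which both factors of $A^c$ have positive rank, so that $A^c(k)$ is Zariski dense.

\end{document}
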